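\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\C{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\OO{{\mathcal O}}
\def\OX{{{\mathcal O}_X}}
\def\TX{{{\mathcal T}_X}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\JS{{\mathcal Z}}
\def\eps{\varepsilon}
\def\Ad{\operatorname{Ad}}
\def\Sp{\operatorname{Sp}}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\III{{\rm III}_1}
\def\<{\langle}
\def\>{\rangle}

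\begin{document}

\title[KMS states and the classification of dynamics]
{KMS states of type III$_1$ and the classification of quasi-free dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A flow on a unital separable simple nuclear C$^*$-algebra that has a KMS state of type $\III$, and satisfies a comparison condition relative to that state, is determined up to cocycle conjugacy by the inverse temperature and the $KK$-class of the algebra with its unit. Every unital UCT Kirchberg algebra carries exactly one such flow for each nonzero inverse temperature. We verify the comparison condition for a large class of quasi-free dynamics on Cuntz-Pimsner algebras. In particular, aperiodic quasi-free flows with positive frequencies on a Cuntz algebra $\OO_n$, or on a simple Cuntz-Krieger algebra, are classified by their inverse temperature. For $\OO_2$ this answers a question of Kishimoto.
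\end{abstract}
\maketitle

\section*{Introduction}

The quasi-free flows $\gamma_t(s_k)=e^{it\lambda_k}s_k$ on the Cuntz algebras $\OO_n$, $2\le n<\infty$, are basic examples in the theory of KMS states. When the frequencies $\lambda_k$ are positive there is exactly one KMS state, and its inverse temperature solves $\sum_ke^{-\beta\lambda_k}=1$, \cite{OP,Ev}. Laca and Neshveyev \cite{LN} explained this and many similar computations by describing the KMS states of quasi-free dynamics on the algebras of Pimsner \cite{Pim} through traces on the coefficients. Our subject is the converse problem, namely how much of the dynamics the equilibrium states remember.

If the frequencies generate a dense subgroup of $\R$, the KMS state generates the injective factor of type $\III$. By the uniqueness theorem of Connes and Haagerup \cite{Co,Ha}, the flow on the weak closure then depends, up to cocycle conjugacy, only on $\beta$. Kishimoto \cite{Ki} asked whether the same is true on $\OO_2$ itself; see also \cite[Problem LV]{STW}. The general classification theorems for flows on Kirchberg algebras, due to Szab\'o \cite{Sz1} and to Gabe and Szab\'o \cite{GS2}, require the Rokhlin property, which excludes KMS states. The closest earlier result is that of Neagu \cite{Ne}, who answered Kishimoto's question for a generic set of frequencies on $\OO_2$ by applying \cite{Sz1} to the dual flow.

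We prove a C$^*$-algebraic counterpart of the Connes-Haagerup theorem. It concerns flows on unital separable simple nuclear C$^*$-algebras that have a KMS state of type $\III$ and satisfy a comparison condition: almost invariant elements of small measure can be moved, almost invariantly, underneath those of large measure. \emph{Two such flows are cocycle conjugate if and only if their inverse temperatures agree and the algebras are unitally $KK$-equivalent} (Theorem~\ref{main}). Neither the UCT nor a Rokhlin property is assumed. We then show that, for quasi-free dynamics on finitely generated bimodules and under a mild assumption on the coefficients, the hypotheses follow from uniqueness of the trace on the crossed product (Theorem~\ref{pimsner}). This settles Kishimoto's question for all frequencies, together with its analogues for $\OO_n$ and for Cuntz-Krieger algebras. It also produces a flow of this kind on every unital UCT Kirchberg algebra, at every $\beta\ne0$.

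The strategy is modelled on the trace-kernel method of Schafhauser \cite{Sch}, developed further in \cite{CGSTW}, with the KMS state in place of the trace. An embedding is first constructed in the ultrapower of the factor and is then lifted to the ultrapower of the C$^*$-algebra. In type $\III$ the quotient contains approximately central copies of $\OO_2$ generated by eigenoperators. They remove the obstruction to lifting, and they are the reason why no invariant besides $\beta$ and the $KK$-class survives.

The paper has four sections. Section~1 contains the facts about ultrapowers. In Section~2 we introduce comparison and use it to embed equivariant Hilbert modules into the kernel of the KMS state. In Section~3 we classify lifts, with the help of the stable uniqueness theorem of Gabe and Szab\'o \cite{GS1}, and then flows. In Section~4 we establish comparison for quasi-free dynamics, by estimating the induced traces of \cite{LN} on narrow energy windows of the Fock module, and we discuss examples.

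\section{Preliminary results on ultrapowers.}

A \emph{flow} is a point-norm continuous one-parameter automorphism group. Flows $\alpha$ on $A$ and $\gamma$ on $B$, with $A$ and $B$ unital, are \emph{cocycle conjugate} if $\rho\circ\alpha_t=\Ad u_t\circ\gamma_t\circ\rho$ for an isomorphism $\rho\colon A\to B$ and a norm-continuous unitary $\gamma$-cocycle $u$. An element $x$ has \emph{frequency} $p$ if $\gamma_t(x)=e^{ipt}x$ for all $t$, and it is \emph{$\eps$-invariant} if $\max_{|t|\le1}\|\gamma_t(x)-x\|<\eps$.

By a \emph{system of type $\III$} at inverse temperature $\beta\ne0$ we mean a triple $(B,\gamma,\phi)$, where $B$ is a unital separable simple nuclear C$^*$-algebra, $\gamma$ is a flow, and $\phi$ is a $(\gamma,\beta)$-KMS state such that $M=\pi_\phi(B)''$ is a factor of type $\III$. Fix such a system and a free ultrafilter $\omega$ on $\NN$.

Let $N=M^\omega$ be the Ocneanu ultrapower, with its faithful normal state $\phi^\omega$. By \cite[Theorem 4.1]{AH} the termwise action of $\gamma$ on $N$ is the rescaled modular group, $\gamma_t=\sigma^{\phi^\omega}_{-t/\beta}$. Thus the fixed point algebra $N^\gamma$ is the centralizer of $\phi^\omega$. We write $N_c$ for the C$^*$-algebra of elements with norm-continuous orbits. Ando and Haagerup showed that $N$ is a type III factor whose faithful normal states are all unitarily conjugate, and that $N^\gamma$ is a factor of type ${\rm II}_1$, \cite[Theorem 4.20, Proposition 4.24]{AH}. We shall also use that there is only one injective $\III$ factor with separable predual \cite{Co,Ha}.

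\begin{lemma}\label{vN}
The algebra $N$ has the following properties.
\begin{enumerate}
\item[\rm(i)] For every $p\in\R$ and every nonzero projection $r\in N^\gamma$ there is a nonzero partial isometry $v\in N$ of frequency $p$ with $vv^*\le r$.

\item[\rm(ii)] For every separable set $S\subset N_c$ and $k\ge1$ there are nonzero projections $r_1,\dots,r_k\in N^\gamma$ with sum $1$ such that $\|r_ixr_i-\phi^\omega(x)r_i\|\le4k^{-1/2}\|x\|$ for $x\in S$.

\item[\rm(iii)] For every separable set $S\subset N_c$ there is a unital copy of $\OO_2$ in $N\cap S'$ whose two generators have frequency $\beta^{-1}\log2$.

\item[\rm(iv)] If $(A,\alpha,\psi)$ is a system of type $\III$ at the same $\beta$, there is a unital equivariant $*$-homomorphism $\theta\colon A\to N_c$ with $\phi^\omega\circ\theta=\psi$. Any two such are conjugate by a unitary in $N^\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
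(i) Given $c\in(0,1]$, take an isometry $v$ with $vv^*\in N^\gamma$ and $\phi^\omega(vv^*)=c$. Multiplying $v$ on the right by a unitary we arrange that $c^{-1}\phi^\omega(v\cdot v^*)=\phi^\omega$, and then $\sigma_t^{\phi^\omega}(v)=c^{it}v$. Hence there are isometries or coisometries of every frequency. Since $N^\gamma$ is a factor, we can multiply them on the left by a partial isometry in $N^\gamma$ to get (i).

The ultrapowers of any two faithful normal states of $M$ are conjugate in $N$. In (ii) and (iii) we may therefore replace $\phi$ by any such state, and $\gamma$ by its rescaled modular group.

(ii) Choose a state whose centralizer has trivial relative commutant in $M$, for instance a product of two Powers states. For such a state, \cite[Theorem A]{HI} says that any two $\gamma$-invariant von Neumann subalgebras of $N$ with separable predual become free after one of them is conjugated by a unitary in $N^\gamma$. So there is a partition of unity $r_1,\dots,r_k$ in $N^\gamma$, with $\phi^\omega(r_i)=1/k$, that is free from the von Neumann algebra $P$ generated by the orbits of $S$. In the Hilbert space of the free product let $Q$ be the projection onto the words that begin with a letter from $P$. Then $Qr_iQ=k^{-1}Q$, and $(1-Q)y(1-Q)=0$ for $y\in P\cap\ker\phi^\omega$. Hence
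$$
\|r_iyr_i\|=\|r_iQyr_i+r_i(1-Q)yQr_i\|\le2k^{-1/2}\|y\|,
$$
and we take $y=x-\phi^\omega(x)$.

(iii) Let $P$ now be the factor generated by $\OO_2$ in the representation of the KMS state of its gauge action. Then $M\cong M\bar\otimes P\bar\otimes P\bar\otimes\cdots$, and we use the product state. The generators $s^{(k)}_1,s_2^{(k)}$ of the $k$th copy of $P$ have the required frequency, and $[s_i^{(k)},x]\to0$ $*$-strongly for each $x\in M$. The sequences $(s_i^{(k(n))})_n$ have the desired property if $k(n)$ grows fast enough.

(iv) Identify $M_A=\pi_\psi(A)''$ with $M\subset N$. Conjugation by a unitary that carries $\psi^\omega$ to $\phi^\omega$ gives $\theta$.

Let $\theta_1,\theta_2$ be two such maps. They extend to normal embeddings of $M_A$, whose ranges admit $\phi^\omega$-preserving conditional expectations $E_1,E_2$. Fix $\eps>0$. By \cite{CS} we can write $(M_A,\chi)$ as an infinite tensor product of matrix algebras, for a faithful normal state $\chi$ with $\|\chi-\psi\|<\eps$. Let $F$ be the product of finitely many of these factors and put $\chi_i=\chi\circ\theta_i^{-1}\circ E_i$. Then $\|\chi_i-\phi^\omega\|<\eps$, and $\chi_i$ is a product state for the decomposition $N=\theta_i(F)\otimes(N\cap\theta_i(F)')$. The maps $\theta_i|_F$ are unitarily conjugate. The relative commutants are isomorphic to $N$, so their faithful normal states are conjugate as well. Hence there is a unitary $v\in N$ with $\Ad v\circ\theta_1=\theta_2$ on $F$ and $\chi_2\circ\Ad v=\chi_1$. It follows that $\|[v,\phi^\omega]\|<2\eps$ and, for contractions $a\in A$,
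$$
\|v\theta_1(a)v^*-\theta_2(a)\|^2_{\phi^\omega}\le4\inf_{b\in F}\|a-b\|_\chi^2+4\eps .
$$
Represent $v$ by unitaries $v_n\in M$. Then $\|[v,\phi^\omega]\|=\lim_\omega\|[v_n,\phi]\|$, and sequences of unitaries for which this limit vanishes define elements of $N^\gamma$, see \cite[Section 4]{AH}. Letting $\eps\to0$ and $F$ grow, and taking a diagonal sequence, we get the required unitary.
\end{proof}

Let $B_\omega$ be the C$^*$-algebra of bounded sequences $(b_n)$ in $B$ for which $t\mapsto(\gamma_t(b_n))_n$ is norm-continuous, modulo those with $\lim_\omega\|b_n\|=0$. It carries a flow, again denoted by $\gamma$, and $\iota\colon B\to B_\omega$ denotes the diagonal embedding.

By the \emph{diagonal argument} we mean Kirchberg's $\eps$-test \cite[Lemma A.1]{Kir}: if countably many conditions of the form $\lim_\omega f_n(x_n)=0$ can be satisfied approximately, finitely many at a time, then they can be satisfied exactly. Our unknowns $x_n$ will be countable families of elements with prescribed norm bounds, or completely positive contractions from a separable nuclear algebra. In the latter case the Choi-Effros theorem supplies representing sequences. Conditions that involve $t$ are imposed uniformly on compact sets. In every application they force
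$$
\lim_{\delta\to0}\,\lim_\omega\,\max_{|t|\le\delta}\|\gamma_t(x_n)-x_n\|=0
$$
(pointwise, in the case of maps). The solution is then a norm limit of its smoothings $\int g(t)\gamma_t(\cdot)\,dt$, so it lies in $B_\omega$.

For separable $A$ and arbitrary $C$ we let $KK(A,C)$ be the direct limit of the groups $KK(A,C_0)$ over the separable subalgebras $C_0\subset C$.

\begin{lemma}\label{ext}
The natural map $q\colon B_\omega\to N_c$ is a surjective equivariant $*$-homomorphism. Let $J$ be its kernel.
\begin{enumerate}
\item[\rm(i)] Contractions of frequency $p$ in $N$ lift to contractions of frequency $p$, and unitaries in $N^\gamma$ lift to unitaries in $B_\omega^\gamma$.

\item[\rm(ii)] For every separable C$^*$-algebra $B_0\subset B_\omega$ there is a positive contraction in $J^\gamma$ that commutes with $B_0$ and acts as a unit on $B_0\cap J$.

\item[\rm(iii)] If $A$ is separable and nuclear, then $KK(A,J)\to KK(A,B_\omega)$ is an isomorphism.
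\end{enumerate}
\end{lemma}

\begin{proof}
Smoothed bounded sequences define elements of $N$, and smoothing in $N$ is computed termwise, \cite[Lemma 4.14]{AH}. So $q$ is well defined. By Kaplansky's theorem every element of $N$ is represented by a bounded sequence in $B$. The range of $q$ therefore contains all smoothed elements, and these are dense in $N_c$.

(i) If $b$ lifts an element of frequency $p$, so does $T^{-1}\int_0^Te^{-ipt}\gamma_t(b)\,dt$. The diagonal argument, as $T\to\infty$, gives a lift of frequency $p$. The rest is functional calculus, since unitaries in $N^\gamma$ are exponentials.

(ii) We may assume that $B_0$ is invariant. Average a quasicentral approximate unit of $B_0\cap J$ over $[0,T]$ and apply the diagonal argument.

(iii) By Lemma~\ref{vN}(iii), the inclusion of a separable subalgebra $Q_0$ in $N_c$ factors through $Q_0\otimes\OO_2$. Hence $KK^i(A,N_c)=0$ for $i=0,1$. Since $A$ is nuclear, every extension $0\to B_0\cap J\to B_0\to q(B_0)\to0$ with $B_0$ separable gives a six-term exact sequence for $KK(A,\cdot)$. We pass to the direct limit.
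\end{proof}

\section{Comparison and equivariant Hilbert modules.}

The following condition is a dynamical form of strict comparison with respect to a unique trace. It involves no approximately central elements.

\begin{definition}\label{compdef}
A system $(B,\gamma,\phi)$ has \emph{comparison} if for every $\eps>0$ there is $\delta>0$ with the following property. Whenever $e,f\in B$ are $\delta$-invariant positive contractions such that
$$
\phi(e)<\delta,\qquad\phi(f-f^2)<\delta,\qquad\phi(f)>\eps,
$$
there is an $\eps$-invariant $x\in B$ with $\|x^*x-e\|<\eps$ and $\|fx-x\|<\eps$.
\end{definition}

In this section and the next, $(B,\gamma,\phi)$ is a system of type $\III$ with comparison.

\begin{lemma}\label{move}
Let $e\in J^\gamma$ be a positive contraction and $S\subset J$ a separable set. Let $z\in B_\omega$ be a contraction of some frequency such that $q(z)$ is a nonzero partial isometry. Then there is $x\in J^\gamma$ with $x^*x=e$, $z^*zx=x$ and $Sx=0$.
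\end{lemma}

\begin{proof}
Let $d\in J^\gamma$ be a positive contraction that commutes with $z$ and acts as a unit on $S$. Then $f=(1-d)z^*z$ is an invariant positive contraction that lifts a nonzero projection. Definition~\ref{compdef}, applied to representing sequences, gives $x\in B_\omega^\gamma$ with $x^*x=e$ and $fx=x$. Clearly $x\in J$. Since $f\le1-d$ and $f\le z^*z\le1$, we have $dx=0$ and $z^*zx=x$.
\end{proof}

\begin{proposition}\label{uniqueKMS}
The flow $\gamma$ has no KMS state other than $\phi$, and no inverse temperature other than $\beta$.
\end{proposition}

\begin{proof}
Let $\phi'$ be a $(\gamma,\beta')$-KMS state, $\beta'\in\R$. The limit state $\phi'_\omega$ on $B_\omega$ is again KMS, so it is centralized by $B_\omega^\gamma$. For a positive contraction $e\in J^\gamma$, repeated use of Lemma~\ref{move} gives $x_1,x_2,\ldots\in J^\gamma$ with $x_i^*x_j=\delta_{ij}e$. Then $k\phi'_\omega(e)=\phi'_\omega(\sum_{i\le k}x_ix_i^*)\le1$ for all $k$, so $\phi'_\omega(e)=0$. By Lemma~\ref{ext}, $\phi'_\omega$ descends to a state of $N_c$ centralized by $N^\gamma$. With the projections of Lemma~\ref{vN}(ii) we find that $\phi'(b)=\sum_i\phi'_\omega(r_ibr_i)$ is arbitrarily close to $\phi(b)$. Thus $\phi'=\phi$, and $\beta'=\beta$ because the modular group is nontrivial.
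\end{proof}

Now let $\alpha$ be a flow on a unital separable nuclear C$^*$-algebra $A$, and let $\theta\colon A\to N_c$ be a unital injective equivariant $*$-homomorphism. The case $A=\C$ is allowed. Fix an equivariant unital completely positive lift $L\colon A\to B_\omega$ of $\theta$. One is obtained by applying the diagonal argument to the averages $T^{-1}\int_0^T\gamma_t\circ L_0\circ\alpha_{-t}\,dt$ of a Choi-Effros lift $L_0$.

Call a subalgebra $C\subset J$ \emph{admissible} if $C=B_0\cap J$ for a separable invariant C$^*$-algebra $B_0\supset L(A)$. Then $L(A)$ multiplies $C$, and $C$ contains the elements $L(ab)-L(a)L(b)$. An \emph{equivariant $C$-module} is a countably generated right Hilbert $C$-module $E$ with a strongly continuous one-parameter group $U$ such that $\<U_t\xi,U_t\eta\>=\gamma_t(\<\xi,\eta\>)$. A linear map $\ell\colon A\to B(E)$ is \emph{covariant} if $U_t\ell(a)U_{-t}=\ell(\alpha_t(a))$. Representations are not assumed to be unital.

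The next result plays the role that property (SI) of Matui and Sato \cite{MS} has for traces. It allows us to carry any compact perturbation over to $B_\omega$.

\begin{proposition}\label{embed}
Let $C$ be admissible and let $\pi$ be a covariant representation of $A$ on an equivariant $C$-module $E$. Put $\ell=L\oplus0\oplus\pi$ on $C\oplus C\oplus E$. Then there is an equivariant $*$-homomorphism $j\colon K(C\oplus C\oplus E)\to M_2(J)$ that is the identity on $M_2(C)$ and satisfies
\begin{equation}\label{jmod}
j(\ell(a)k)=(L(a)\oplus0)\,j(k)
\end{equation}
for all $a$ and $k$. If $\pi'$ is a representation of $A$ on $C\oplus C\oplus E$ such that $\pi'-\ell$ takes compact values, then
\begin{equation}\label{surgery}
\Phi_{\pi'}(a)=(L(a)\oplus0)+j(\pi'(a)-\ell(a))
\end{equation}
defines a $*$-homomorphism $A\to M_2(B_\omega)$ that lifts $\theta\oplus0$.
\end{proposition}

\begin{proof}
Suppose first that $\pi$ is unital. We shall construct a linear map $V\colon E\to J$ such that
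\begin{equation}\label{V}
(V\xi)^*V\eta=\<\xi,\eta\>,\quad V\pi(a)=L(a)V,\quad VU_t=\gamma_tV,\quad C\cdot V(E)=0.
\end{equation}
Let $\psi=\phi^\omega\circ\theta$, a faithful invariant state of $A$. Let $e\in J^\gamma$ be a positive contraction that acts as a unit on $C$.

We claim that for every $p\in\R$ and every separable $S\subset J$ there is $s\in J$ of frequency $p$ with
\begin{equation}\label{excise}
s^*L(a)s=\psi(a)e\quad(a\in A),\qquad Ss=0.
\end{equation}
Given $\eps>0$ and a finite set $F\subset A$, Lemma~\ref{vN}(i),(ii) gives a nonzero partial isometry $v$ of frequency $p$ with $\|v^*(\theta(a)-\psi(a))v\|<\eps$ for $a\in F$. Lift $v$ to a contraction $z$ of frequency $p$, and let $B_1=C^*(S,L(A),z)$. By Lemma~\ref{move} there is $x\in J^\gamma$ with $x^*x=e$, $z^*zx=x$ and $(B_1\cap J)x=0$. The completely positive contraction $b\mapsto x^*bx$ on $B_1$ then factors through $q(B_1)$. So $s=zx$ satisfies $Ss=0$ and
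$$
\|s^*L(a)s-\psi(a)e\|=\|x^*z^*(L(a)-\psi(a))zx\|<\eps\qquad(a\in F).
$$
The diagonal argument proves the claim.

Let $(H_\psi,\Omega,W)$ be the covariant GNS representation of $\psi$, and let $(p_k)$ be a sequence in which every rational number occurs infinitely often. Put $\mathcal K=\bigoplus_kH_\psi$, with the unitary group $\bigoplus_ke^{ip_kt}W_t$. Choose inductively $s_k$ of frequency $p_k$ as in \eqref{excise}, where $S$ contains $C$ and $s_i^*L(A)$ for $i<k$. Since $Cs_k=0$, we have $L(a)L(b)s_k=L(ab)s_k$. It follows that
$$
V_0(a\Omega_k\otimes c)=L(a)s_kc
$$
defines a map satisfying \eqref{V} on the module $\mathcal K\otimes C$.

Next we approximate $E$ by $\mathcal K\otimes C$. Fix $\xi_1,\dots,\xi_n\in E$, a finite set $F\subset A$ and $T>0$. Let $h\in C_c(\R)_+$ be such that $\|h\|_2=1$ and $\int h(s)h(s-t)\,ds$ is close to $1$ for $|t|\le T$. Because $A$ is nuclear and $\psi$ is faithful, the identity map of $A$ approximately factors through finite-dimensional compressions of $H_\psi^{\oplus\infty}$. Hence, for any $\zeta_1,\dots,\zeta_m\in E$, the functions $a\mapsto\<\zeta_i,\pi(a)\zeta_j\>$ are pointwise limits of the corresponding functions of vectors in $H_\psi^{\oplus\infty}\otimes C$. A partition of unity then gives a continuous map $\zeta\mapsto\zeta'$, from any prescribed compact subset of $E$ into $H_\psi^{\oplus\infty}\otimes C$, such that $\<\zeta_1',a\zeta_2'\>$ is uniformly close to $\<\zeta_1,\pi(a)\zeta_2\>$ for $a$ in a prescribed compact set. Define $\eta_i\in L^2(\R)\otimes H_\psi^{\oplus\infty}\otimes C$ by
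$$
\eta_i(s)=h(s)\,(W_s\otimes\gamma_s)(U_{-s}\xi_i)'.
$$
If $\tilde U_t$ is the product of the translation by $t$ with $W_t\otimes\gamma_t$, then
$$
\<\eta_i,a\tilde U_t\eta_j\>=\int h(s)h(s-t)\,\gamma_s\big(\<(U_{-s}\xi_i)',\alpha_{-s}(a)(U_{t-s}\xi_j)'\>\big)\,ds.
$$
With large enough compact sets this is as close as we wish to $\<\xi_i,\pi(a)U_t\xi_j\>$ for $a\in F$ and $|t|\le T$. Rounding the generator of the translations to the lattice $l^{-1}\Z$ changes $\tilde U_t$ by at most $|t|/l$, and it turns $L^2(\R)\otimes H_\psi^{\oplus\infty}$ into a subrepresentation of $\mathcal K$. So we may take $\eta_i\in\mathcal K\otimes C$.

Let now $(\xi_i)$ be dense in $E$. Applying $V_0$ and the diagonal argument we get $x_i\in J$ with
$$
x_i^*L(a)\gamma_t(x_j)=\<\xi_i,\pi(a)U_t\xi_j\>,\qquad Cx_i=0
$$
for all $i,j,a,t$. The assignment $V\xi_i=x_i$ extends to a linear map that preserves inner products. On expanding, $y^*y=0$ both for $y=\gamma_t(V\xi)-VU_t\xi$ and for $y=L(a)V\xi-V\pi(a)\xi$; in the second case we use $L(a)^*L(a)V\xi=L(a^*a)V\xi$. This proves \eqref{V}.

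In general, apply this to $\pi(1)E$ and, with $\C$ in place of $A$, to $(1-\pi(1))E$. Call the resulting maps $V_1$ and $V_2$. Let $\hat V$ send $(c_1,c_2,\xi)$ to the column with entries $c_1+V_1\pi(1)\xi$ and $c_2+V_2(1-\pi(1))\xi$. Then $\hat V$ is equivariant, preserves inner products, and intertwines $\ell$ with $L\oplus0$. Thus $j(\theta_{\xi,\eta})=(\hat V\xi)(\hat V\eta)^*$ has the stated properties.

Finally, $\ell(ab)-\ell(a)\ell(b)$ lies in $M_2(C)$ and is fixed by $j$. Together with \eqref{jmod} this gives
$$
\Phi_{\pi'}(ab)-\Phi_{\pi'}(a)\Phi_{\pi'}(b)=j(\pi'(ab)-\pi'(a)\pi'(b))=0.\qedhere
$$
\end{proof}

\section{Classification of lifts and of flows.}

We keep $A$, $\alpha$, $\theta$ and $L$ as above. A \emph{Cuntz pair} on a Hilbert $C$-module $E$ consists of two covariant representations $(\pi_\pm,U^\pm)$ such that $\pi_+-\pi_-$ takes values in $K(E)$ and $t\mapsto U^+_tU^-_{-t}-1$ is a norm-continuous function with values in $K(E)$. We need three facts about them.
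\begin{enumerate}
\item[(a)] Every element of $KK^\R(A,C)$ is the class of a Cuntz pair, \cite[Theorem 3.5]{Th1}.

\item[(b)] The forgetful map $KK^\R(A,C)\to KK(A,C)$ is an isomorphism, \cite[Section 5]{Kas}.

\item[(c)] If the class of a Cuntz pair vanishes, there are a covariant representation $(\pi,U)$ on a module $E'$ and unitaries $w_n\in1+K(E\oplus E')$ such that
$$
w_n(\pi_+\oplus\pi)(a)w_n^*\to(\pi_-\oplus\pi)(a),\qquad w_n(U_t^+\oplus U_t)w_n^*(U_t^-\oplus U_t)^{-1}\to1
$$
in norm, for every $a\in A$ and uniformly for $t$ in compact sets.
\end{enumerate}
Fact (c) is the main theorem of \cite{GS1}. It is stated there for \emph{anchored} pairs, those for which the pair $(U^+,U^-)$ alone is null-homotopic. For flows this is automatic. Indeed, conjugation by a unitary of $1+K(E)$ close to $1$ makes the cocycle $U_t^+U_{-t}^-$ differentiable, and its generator can then be scaled to zero.

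\begin{lemma}\label{unique}
Suppose that $L$ is a $*$-homomorphism. Let $\Phi\colon A\to M_2(B_\omega)$ be a $*$-homomorphism lifting $\theta\oplus0$, and let $u$ be a norm-continuous $\gamma$-cocycle in $1+M_2(J)$ with $\Ad u_t\circ\gamma_t\circ\Phi=\Phi\circ\alpha_t$. If $[\Phi]=[L]$ in $KK(A,B_\omega)$, then there is a unitary $w\in1+M_2(J)$ such that $\Ad w\circ\Phi=L\oplus0$ and $\gamma_t(w)=wu_t$.
\end{lemma}

\begin{proof}
Take a separable invariant $B_0$ that contains $L(A)$ and the entries of $\Phi(A)$ and of $u$, and put $C=B_0\cap J$. Then $(\Phi,u_t\gamma_t)$ and $(L\oplus0,\gamma_t)$ form a Cuntz pair on $C\oplus C$. Its class in $KK(A,C)$ maps to $[\Phi]-[L]$, so by Lemma~\ref{ext}(iii) it vanishes if $B_0$ is large enough. By (b) we can apply (c), and we obtain $\pi$ and $w_n$.

Let $j$ be given by Proposition~\ref{embed} for $\pi$, and put $\hat w_n=1+j(w_n-1)$. Then
$$
\hat w_n\Phi(a)-(L(a)\oplus0)\hat w_n=j\big(w_n(\Phi\oplus\pi)(a)-(L\oplus0\oplus\pi)(a)w_n\big)\to0.
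$$
Since $j$ is equivariant, also $\hat w_nu_t\gamma_t(\hat w_n^*)\to1$ uniformly on compact sets. The diagonal argument gives $w$.
\end{proof}

\begin{theorem}\label{lifts}
For every $\kappa\in KK(A,B_\omega)$ with $\kappa_*[1]=[1]$ there is a unital equivariant $*$-homomorphism $A\to B_\omega$ of class $\kappa$ that lifts $\theta$. It is unique up to conjugation by a unitary in $B_\omega^\gamma$.
\end{theorem}

\begin{proof}
Given two lifts $\Psi_1,\Psi_2$, apply Lemma~\ref{unique} to $L=\Psi_1$, $\Phi=\Psi_2\oplus0$ and $u=1$. The unitary $w$ is invariant and commutes with $1\oplus0$, so its upper corner conjugates $\Psi_2$ to $\Psi_1$.

For existence we first construct some equivariant $*$-homomorphism $\Phi_0\colon A\to M_2(B_\omega)$ lifting $\theta\oplus0$. Put $p=\beta^{-1}\log2$. By Lemmas~\ref{vN}(iii) and~\ref{ext}(i) there are $s_1,s_2\in B_\omega$ of frequency $p$ whose images generate a unital copy of $\OO_2$ commuting with $\theta(A)$. By functional calculus we may assume that the row $S=(s_1,s_2)$ is a contraction. Let $C=B_0\cap J$ be admissible, with $s_1,s_2\in B_0$.

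Consider triples $(E,U,\ell)$ formed by an equivariant $C$-module and a covariant linear map. A subscript $s\in\R$ on a triple means that $U_t$ is replaced by $e^{ist}U_t$. We write $\sim$ between two triples if, after adding to each a triple with $\ell=0$, there is a unitary that intertwines the groups exactly and the maps modulo compact operators. Let $\X=(C,\gamma,L)$. The operator $S\colon\X_p\oplus\X_p\to\X$ intertwines the groups. Modulo compact operators it is a unitary that intertwines the maps. Its unitary dilation
$$
\begin{pmatrix}S&(1-SS^*)^{1/2}\\(1-S^*S)^{1/2}&-S^*\end{pmatrix}
$$
therefore shows that $\X_p\oplus\X_p\sim\X$, or equivalently
\begin{equation}\label{double}
\X\oplus\X\sim\X_{-p}.
\end{equation}

Let $\Pi$ be the Stinespring representation on $A\otimes_LC$. It is covariant for $\alpha_t\otimes\gamma_t$. The submodule $1\otimes C$ is invariant and complemented, and the compression of $\Pi$ to it is $\X$. Let $\Y$ be the compression to the complement. The off-diagonal corners of $\Pi(a)$ are compact, because $L(a^*a)-L(a)^*L(a)\in C$. So $\Pi\sim\X\oplus\Y$. Fix $n\ge1$ and put $\mu=-p/n$. By \eqref{double},
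$$
\X\oplus\bigoplus_{k=0}^{n-1}\Pi_{k\mu}\ \sim\ \X\oplus\bigoplus_{k=0}^{n-1}(\X_{k\mu}\oplus\Y_{k\mu})\ \sim\ \bigoplus_{k=1}^{n}(\X_{k\mu}\oplus\Y_{(k-1)\mu}).
$$
On each summand on the right the map is a compact perturbation of the representation $\Pi$, and the group is within $|\mu t|$ of one for which $\Pi$ is covariant. Thus there are a covariant representation $\pi$ on some $E$ and a representation $\pi'$ on $C\oplus C\oplus E$, such that $\pi'$ is a compact perturbation of $L\oplus0\oplus\pi$ and
$$
\|U_t\pi'(a)U_{-t}-\pi'(\alpha_t(a))\|\le2|pt|\,\|a\|/n.
$$
The $*$-homomorphism $\Phi_{\pi'}$ of \eqref{surgery} lifts $\theta\oplus0$ and is equivariant up to the same error. Letting $n\to\infty$, the diagonal argument gives $\Phi_0$.

Next we correct the class. By Lemma~\ref{ext}(iii) we can enlarge $B_0$ so that it contains the entries of $\Phi_0(A)$ and so that $\kappa-[\Phi_0]$ is the image of an element of $KK(A,C)$. By (a) and (b), this element is the class of a Cuntz pair $(\pi_\pm,U^\pm)$ on some $E$. Let $j$ be given by Proposition~\ref{embed} for $(\pi_-,U^-)$, and put
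$$
\Phi=\Phi_{\Phi_0\oplus\pi_+}=\Phi_0+j\circ(0\oplus(\pi_+-\pi_-)),\qquad u_t=1+j(0\oplus(U_t^+U^-_{-t}-1)).
$$
Then $u$ is a $\gamma$-cocycle, and $\Ad u_t\circ\gamma_t\circ\Phi=\Phi\circ\alpha_t$ by \eqref{jmod}. The pair $(\Phi,\Phi_0)$ is the image under $j$ of the pair $(\Phi_0\oplus\pi_+,\Phi_0\oplus\pi_-)$, and $j$ is the inclusion map on the full corner $M_2(C)$. Hence $[\Phi]-[\Phi_0]=\kappa-[\Phi_0]$.

In particular $[\Phi(1)]=[1]$. Lemma~\ref{unique}, with $\C$ in place of $A$, gives a unitary $w\in1+M_2(J)$ with $w\Phi(1)w^*=1\oplus0$ and $\gamma_t(w)=wu_t$. The upper corner of $\Ad w\circ\Phi$ is the required lift.
\end{proof}

We come to the main theorem. The passage from $B_\omega$ to $B$ in its proof is a version of the reparametrization argument of \cite{Ph,Ga}.

\begin{theorem}\label{main}
Let $(A,\alpha,\psi)$ and $(B,\gamma,\phi)$ be systems of type $\III$ with comparison. Then $\alpha$ and $\gamma$ are cocycle conjugate if and only if the two inverse temperatures are equal and there is an invertible $\kappa\in KK(A,B)$ with $\kappa_*[1_A]=[1_B]$.
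\end{theorem}

\begin{proof}
Cocycle conjugate flows have the same set of inverse temperatures \cite[Section 10.4]{Th2}, so necessity follows from Proposition~\ref{uniqueKMS}.

Assume that the inverse temperatures are equal. If $\Phi\colon A\to B_\omega$ is a unital equivariant $*$-homomorphism, then $\phi^\omega\circ q\circ\Phi$ is a KMS state, hence equal to $\psi$. Lemma~\ref{vN}(iv), Lemma~\ref{ext}(i) and Theorem~\ref{lifts} now give the following.
\begin{enumerate}
\item[$(*)$] Every unit-preserving class in $KK(A,B_\omega)$ contains a unital equivariant $*$-homomorphism, which is unique up to conjugation by an invariant unitary.
\end{enumerate}
This holds for every free ultrafilter on a countable set.

Let $\Phi$ correspond to $\iota_*\kappa$, and represent it by unital completely positive maps $\Phi_n\colon A\to B$. Choose increasing finite sets $F_k\subset A$ with dense union. Write $n\approx_km$ if there is a $2^{-k}$-invariant unitary $w\in B$ with $\|w\Phi_m(a)w^*-\Phi_n(a)\|<2^{-k}$ for $a\in F_k$. The two coordinate projections of $\NN\times\NN$ induce equivariant embeddings $B_\omega\to B_{\omega\otimes\omega}$ that agree on $B$. Their compositions with $\Phi$ have the same class, so they are conjugate by $(*)$. This means that each set
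$$
S_k=\{n\mid\{m\mid n\approx_km\}\in\omega\}
$$
belongs to $\omega$. We can therefore choose inductively $n_k\in S_k$ with $n_k\approx_kn_{k+1}$, in such a way that the maps $\Phi_{n_k}$ are asymptotically multiplicative and equivariant. Let $w_k$ witness $n_k\approx_kn_{k+1}$ and put $W_k=w_1\cdots w_{k-1}$. The limits
$$
\rho(a)=\lim_kW_k\Phi_{n_k}(a)W_k^*,\qquad u_t=\lim_kW_k\gamma_t(W_k^*)
$$
exist, the second uniformly on compact sets. They define a unital $*$-homomorphism $\rho\colon A\to B$ and a cocycle $u$ with $\rho\circ\alpha_t=\Ad u_t\circ\gamma_t\circ\rho$.

For $\omega$-almost all $m$ there is a unitary $w_{k,m}$ witnessing $n_k\approx_km$. The diagonal argument, applied to the sequences $(W_kw_{k,m})_m$, gives a unitary $W\in B_\omega$ with $W\gamma_t(W^*)=u_t$ and $\iota\circ\rho=\Ad W\circ\Phi$. In particular $[\iota\circ\rho]=\iota_*\kappa$.

Starting from $\kappa^{-1}$ we obtain in the same way $\rho'\colon B\to A$, $u'$ and $W_k'$. Since $u'$ is norm-continuous, $\rho'$ induces a map $\rho'_\omega\colon B_\omega\to A_\omega$, and
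$$
[\iota\circ\rho'\circ\rho]=(\rho'_\omega)_*\iota_*\kappa=\kappa\otimes_B[\iota\circ\rho']=\kappa\otimes_B\iota_*\kappa^{-1}=[\iota].
$$
The cocycle that accompanies $\rho'\circ\rho$ is $v_t=\rho'(u_t)u'_t$. It is the limit of $Y_k\alpha_t(Y_k^*)$, uniformly on compact sets, where $Y_k=\rho'(W_k)W_k'$. So $Y=(Y_k)_k$ lies in $A_\omega$, and $\Ad Y^*\circ\iota\circ\rho'\circ\rho$ is equivariant. By $(*)$ this map equals $\Ad Z\circ\iota$ for an invariant unitary $Z$. From a sequence representing $YZ$ we extract unitaries $y_n\in A$ with
$$
\Ad y_n\to\rho'\circ\rho\ \text{ pointwise},\qquad y_n\alpha_t(y_n^*)\to v_t\ \text{ uniformly on compact sets}.
$$
The same holds for the composition in the other order. Szab\'o's two-sided intertwining theorem \cite{Sz2} says that two cocycle morphisms between separable C$^*$-algebras, whose compositions are approximately inner in this sense, are approximately unitarily equivalent to mutually inverse cocycle conjugacies.
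\end{proof}

\begin{corollary}\label{dual}
Let $(B,\gamma,\phi)$ be a system of type $\III$ with comparison. Then each $\gamma_s$ is approximately inner through asymptotically invariant unitaries, and the dual flow on $B\rtimes_\gamma\R$ has the Rokhlin property.
\end{corollary}

\begin{proof}
The maps $\iota\circ\gamma_s$ and $\iota$ are equivariant and homotopic. By $(*)$, $\iota\circ\gamma_s=\Ad w\circ\iota$ for an invariant unitary $w=(w_n)$. If $e^{isH}$ are the canonical unitaries of the crossed product, the unitaries $w_n^*e^{isH}$ asymptotically commute with $B\rtimes_\gamma\R$ along $\omega$. They are eigenvectors of the dual flow, and every frequency occurs as $s$ varies.
\end{proof}

\section{Quasi-free dynamics on Pimsner algebras.}

We now use the notation of \cite{LN}. The letter $A$ denotes a unital separable nuclear algebra of coefficients, and $X$ is a full finitely generated Hilbert $A$-bimodule with unital injective left action. Let $D$ be a selfadjoint bimodule map of $X$ with $0<\lambda\le D\le\Lambda$. The quasi-free dynamics on the Toeplitz algebra $\TX$ and on its quotient $\OX=\TX/K(\F)$ is given by $\gamma_t(T_\xi)=T_{e^{itD}\xi}$ and $\gamma_t|_A={\rm id}$. On the Fock module $\F=\bigoplus_{n\ge0}X^{\otimes n}$ it is implemented by $e^{it\D}$, where
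$$
\D=\bigoplus_nD_n,\qquad D_0=0,\qquad D_n=D_{n-1}\otimes1+1\otimes D.
$$
Since $n\lambda\le D_n\le n\Lambda$, the operator $g(\D)$ lives on finitely many summands for $g\in C_c(\R)$.

A tracial state $\tau$ on $A$ induces a trace $\Tr_\tau$ on $K(\F)$, with $\Tr_\tau(\theta_{\xi,\eta})=\tau(\<\eta,\xi\>)$. We write $d_\tau(k)=\lim_n\Tr_\tau(k^{1/n})$ for $k\ge0$. By \cite[Section 2]{LN}, the $(\gamma,\beta)$-KMS states of $\OX$, for $\beta>0$, correspond to the $\tau$ such that $\Tr_\tau(ae^{-\beta D})=\tau(a)$ for all $a\in A$.

Let $e^{itH}$ be the canonical unitaries of a crossed product by $\gamma$. A $(\gamma,\beta)$-KMS state $\phi$ has a dual trace $\hat\phi$ on $\OX\rtimes_\gamma\R$, see \cite{KK}. It is densely defined and lower semicontinuous, and
$$
\hat\phi(g(H)bg(H))=\phi(b)\int g(s)^2e^{\beta s}\,ds\qquad(b\in\OX,\ g\in C_c(\R)_+).
$$

We assume that $A$ has \emph{finite radius of comparison} \cite{To}. That is, there is $r\ge0$ such that, for positive matrices $a,b$ over $A$, the inequalities $d_\tau(a)+r<d_\tau(b)$ for all tracial states $\tau$ imply that $a$ is Cuntz subequivalent to $b$. This holds for finite-dimensional algebras, for $C(Y)$ with $\dim Y<\infty$, and for simple stably finite algebras that absorb the Jiang-Su algebra $\JS$.

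\begin{theorem}\label{pimsner}
In addition to the assumptions above, suppose that $\OX$ is simple. Suppose also that $\phi$ is a $(\gamma,\beta)$-KMS state, $\beta>0$, such that every densely defined lower semicontinuous trace on $\OX\rtimes_\gamma\R$ is a multiple of $\hat\phi$. Then $(\OX,\gamma,\phi)$ is a system of type $\III$ with comparison.
\end{theorem}

The proof uses a renewal theorem for the Fock module. For $R\ge0$ let $\pi_R\colon\TX\rtimes_\gamma\R\to K(\F)$ be the Fock representation with $H\mapsto\D-R$. Fix $g_0\in C_c(\R)_+$, strictly positive on $[0,\Lambda]$, with $\int g_0(s)e^{\beta s}ds=1$, and put $\nu(\tau,R)=\Tr_\tau(g_0(\D-R))$. We regard $\hat\phi$ also as a trace on $\TX\rtimes_\gamma\R$.

\begin{lemma}\label{renewal}
Under the assumptions of Theorem~\ref{pimsner}, let $y\in\TX\rtimes_\gamma\R$ be positive, with $g(H)y=y$ for some $g\in C_c(\R)_+$. Then, as $R\to\infty$ and uniformly in the tracial state $\tau$,
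$$
\nu(\tau,R)^{-1}\Tr_\tau(\pi_R(y))\to\hat\phi(y)\qquad\text{and}\qquad\nu(\tau,R)\to\infty.
$$
\end{lemma}

\begin{proof}
Since $X$ is full, there are $\eta_i\in X$ with $\sum_iT_{\eta_i}^*T_{\eta_i}=1$. Hence, in any unital covariant representation of $\TX$, if $s\in\Sp H$ then $\Sp H$ meets $[s+\lambda,s+\Lambda]$. Applied to the Fock representation induced from $\tau$, where $0\in\Sp H$, this shows that $\nu(\tau,R)>0$ for $R\ge0$. In $\OX$ we also have $\sum_iT_{\xi_i}T_{\xi_i}^*=1$ for suitable $\xi_i\in X$, so there $\Sp H$ meets $[s-\Lambda,s-\lambda]$ as well. Thus $g_0(H)\ne0$ in every nonzero representation of $\OX\rtimes_\gamma\R$, that is, $g_0(H)$ is full.

Take any $R_n\to\infty$ and any tracial states $\tau_n$. For positive $z\in\TX\rtimes_\gamma\R$ put
$$
\tr'(z)=\lim_\omega\nu(\tau_n,R_n)^{-1}\Tr_{\tau_n}(\pi_{R_n}(z)),\qquad\tr(z)=\sup_{\eps>0}\tr'((z-\eps)_+).
$$
Then $\tr$ is a lower semicontinuous trace, \cite[Lemma 3.1]{ERS}. Since $\|\pi_R(z)\|\to0$ for $z\in K(\F)\rtimes\R$, it descends to $\OX\rtimes_\gamma\R$. It is finite on the full element $g_0(H)$, hence densely defined and finite on the Pedersen ideal. So $\tr(g(H))<\infty$ for all $g\in C_c(\R)_+$. The same follows for $\tr'$, because $g\le(g_1-1)_+$ for some $g_1\in C_c(\R)_+$.

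For $y$ as in the statement we have $y\le(y-\eps)_++\eps g(H)$, so $\tr'(y)=\tr(y)$. In particular $\tr(g_0(H))=1$, and therefore $\tr=\hat\phi$. As the sequences were arbitrary, the first assertion follows.

For $y=g_0(H-1)$ it gives $\nu(\tau,R+1)/\nu(\tau,R)\to e^\beta>1$ uniformly. Since $\nu$ is continuous and strictly positive, and the tracial states form a compact set, $\nu\to\infty$ uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pimsner}]
The weak closure of $\OX\rtimes_\gamma\R$ in the representation of $\hat\phi$ is the continuous core of $\pi_\phi(\OX)''$. A nontrivial central projection would split $\hat\phi$ into two non-proportional traces. So the core is a factor, and $\pi_\phi(\OX)''$ is a factor of type $\III$.

To prove comparison we transfer operators from $\F$ to $B=\OX$. On operators that live on finitely many summands of $\F$ define a linear equivariant map $j_X$ into $B$ by $j_X(\theta_{\xi,\eta})=T_\xi T_\eta^*$. It satisfies $j_X(k\otimes1)=j_X(k)$ for $k\in K(X^{\otimes n})$, and $j_X(1_{X^{\otimes n}})=1$.

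For a bounded open interval $I$ let $\F_I$ be the closed span of $g(\D)\F$, $g\in C_c(I)$. Suppose $|I|<\lambda$, and let $\xi,\eta\in\F_I$ be homogeneous of degrees $m<n$. Then $T_\xi^*T_\eta$ has Arveson spectrum in $[-|I|,|I|]$. It is also of the form $T_\zeta$ with $\zeta\in X^{\otimes(n-m)}$, so its spectrum lies in $[\lambda,\infty)$. Hence it vanishes. Consequently
\begin{equation}\label{window}
\text{$j_X$ is a $*$-homomorphism on $K(\F_I)$ whenever $|I|<\lambda$,}
\end{equation}
and the elements of $j_X(K(\F_I))$ have spectrum in $[-|I|,|I|]$.

Suppose that Definition~\ref{compdef} fails for some $\eps_0>0$, and let $e_n,f_n$ be counterexamples for $\delta=1/n$. They define $e\in J^\gamma$ and $f\in B_\omega^\gamma$, where $q(f)$ is a nonzero projection. Fix $0<\eta<\min(\eps_0,\lambda)/4$. Choose $g_1,\dots,g_m\in C_c(\R)_+$ with $\max g_k=1$, each supported in an open interval $I_k$ of length $\eta$, such that $\sum_kg_k^2=1$ on $[0,1+\Lambda]$.

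Split $q(f)$ into $m$ nonzero projections in $N^\gamma$ and lift these to invariant positive contractions. Multiply the lifts by $1-d$, where $d$ is given by Lemma~\ref{ext}(ii) for the algebra that they generate together with $f$. We obtain pairwise orthogonal positive contractions $f^1,\dots,f^m\in B_\omega^\gamma$ that lift nonzero projections and satisfy $ff^k=f^k$.

Call a positive contraction $b\in\TX$ \emph{tame} if its spectrum under $\gamma$ lies in $[-\lambda/3,\lambda/3]$ and it belongs to the closed span of monomials $T_\xi T_\zeta^*$ of bounded degrees. We use the same letter for its image in $B$. Approximating by polynomials and smoothing with a Fej\'er kernel, we can represent $e$ and $f^k$ by sequences of tame elements $e_n'$ and $f^k_n$. If $b$ is tame, then $bT_\xi=T_{b\xi}$ in $B$ for $\xi$ of large degree, and $b$ maps $\F_I$ into $\F_{I+[-\lambda/3,\lambda/3]}$. As $\eta+2\lambda/3<\lambda$, it follows from \eqref{window} that, for large $R$,
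\begin{equation}\label{compress}
j_X(ybz)=j_X(y)\,b\,j_X(z)\qquad(y,z\in K(\F_{I_k+R})).
\end{equation}

We also need a partition of unity in $B$ subordinate to the windows $I_k+R$. Let $h\colon\R\to[0,1]$ be continuous and nondecreasing, with $h(0)=0$ and $h(1)=1$, and put
$$
w=\bigoplus_{l\ge1}\big(h(D_l-R)-h(D_{l-1}-R)\otimes1\big).
$$
The operators $D_l$ and $D_{l-1}\otimes1$ commute, and their difference lies between $\lambda$ and $\Lambda$. So $w$ is a positive contraction that commutes with $\D$ and is supported where $R\le\D\le R+1+\Lambda$. The sum $j_X(w)$ telescopes to $1$. Thus, with
$$
p_k=w\,g_k(\D-R)^2\in K(\F_{I_k+R}),\qquad P_k=j_X(p_k),
$$
we have $\sum_kP_k=1$.

Fix a small $\eps>0$ and consider the positive contractions
$$
b_k=p_k^{1/2}e'_np_k^{1/2},\qquad c_k=g_k(\D-R)f_n^kg_k(\D-R)
$$
in $K(\F_{I_k+R})$. We have
\begin{align*}
d_\tau((b_k-\eps/2)_+)&\le2\eps^{-1}\Tr_\tau(g_k(\D-R)e_n'g_k(\D-R)),\\
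d_\tau((c_k-1+\eps)_+)&\ge\Tr_\tau((c_k-1+\eps)_+).
\end{align*}
By Lemma~\ref{renewal}, the right-hand sides divided by $\nu(\tau,R)$ converge as $R\to\infty$, uniformly in $\tau$, to
$$
2\eps^{-1}\phi(e_n')\,\hat\phi(g_k(H)^2)\qquad\text{and}\qquad\hat\phi\big((g_k(H)f_n^kg_k(H)-1+\eps)_+\big)
$$
respectively. Along $\omega$ the first number tends to $0$. The second tends to
$$
\phi^\omega(q(f^k))\,\hat\phi\big((g_k(H)^2-1+\eps)_+\big)>0.
$$
Indeed, $\|[f_n^k,g_k(H)]\|\to0$ along $\omega$, $q(f^k)$ is a projection, and $\hat\phi(g_k(H)\cdot g_k(H))$ is a bounded functional. This gives the corresponding limit for functions $tP(t)$ with $P$ a polynomial, and we approximate $(t-1+\eps)_+/t$ uniformly by polynomials.

Since $\nu\to\infty$, for $\omega$-almost every $n$ we can choose $R$ so large that \eqref{compress} holds for $e_n'$ and the $f_n^k$, and that
$$
d_\tau((b_k-\eps/2)_+)+r<d_\tau((c_k-1+\eps)_+)\qquad\text{for all $\tau$ and $k$}.
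$$
These operators lie in a corner of a matrix algebra over $A$, so the first is Cuntz subequivalent to the second. Let $\chi\colon[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,\eps]$ and to $1$ on $[2\eps,1]$. We get $z_k\in K(\F_{I_k+R})$ such that $z_k^*z_k=\chi(b_k)$ and $z_kz_k^*$ is in the hereditary subalgebra of $(c_k-1+\eps)_+$. In particular $\|z_k-c_kz_k\|\le\eps$.

Put $Z_k=j_X(z_k)$ and $G_k=j_X(g_k(\D-R))$. By \eqref{window} and \eqref{compress}, $Z_k^*Z_k=\chi(P_k^{1/2}e_n'P_k^{1/2})$ and
$$
Z_k^*(1-G_k^2)Z_k+Z_k^*G_k(1-f_n^k)G_kZ_k=Z_k^*(1-G_kf_n^kG_k)Z_k\le\eps.
$$
Hence $\|Z_k-f_n^kZ_k\|\le2\sqrt\eps$. For $\omega$-almost every $n$ it follows that
$$
\|Z_k-f_nZ_k\|\le3\sqrt\eps,\qquad\|Z_k^*Z_l\|\le5\sqrt\eps\quad(k\ne l).
$$
Let $Y=\sum_kZ_kP_k^{1/2}$ and $x=Y(e_n')^{1/2}$. Since $t(1-\chi(t))\le2\eps$, we have
$$
\|(e_n')^{1/2}P_k^{1/2}(1-Z_k^*Z_k)P_k^{1/2}(e_n')^{1/2}\|\le2\eps.
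$$
Using $\sum_kP_k=1$ we obtain
$$
\|Y\|^2\le1+5m^2\sqrt\eps,\quad\|x^*x-e_n'\|\le2m\eps+5m^2\sqrt\eps,\quad\|f_nx-x\|\le3m\sqrt\eps.
$$
Finally, $Y$ has Arveson spectrum in $[-\eta,\eta]$, so $\|\gamma_t(Y)-Y\|\le\eta|t|\,\|Y\|$ by Bernstein's inequality, while $(e_n')^{1/2}$ is asymptotically invariant. The number $m$ does not depend on $\eps$. If $\eps$ is small enough, then for $\omega$-almost every $n$ the element $x$ satisfies the conclusion of Definition~\ref{compdef} for $e_n$, $f_n$ and $\eps_0$. This is a contradiction.
\end{proof}

We finish with the applications announced in the introduction.

\begin{example}\label{graphs}
Let $\Gamma$ be a finite strongly connected directed graph with more edges than vertices. Then $C^*(\Gamma)$ is a simple Cuntz-Krieger algebra, with relations $s_e^*s_e=p_{r(e)}$ and $p_v=\sum_{s(e)=v}s_es_e^*$. It is of the form $\OX$ with $A$ finite-dimensional. Let $\gamma_t(s_e)=e^{it\lambda_e}s_e$ with $\lambda_e>0$. We call $\gamma$ \emph{aperiodic} if the total weights of the cycles generate a dense subgroup of $\R$. There is a KMS state $\phi$ at the unique $\beta>0$ for which the matrix $(\sum_{e\colon v\to v'}e^{-\beta\lambda_e})_{v,v'}$ has spectral radius $1$.

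For aperiodic $\gamma$ the trace on the crossed product is unique. For $\OO_n$ this is due to Kishimoto and Kumjian \cite{KK}, and in general it follows by the argument of Choquet and Deny, which we recall. Let $\tr$ be a densely defined lower semicontinuous trace. For paths $\mu,\mu'$ of weights $c,c'$, invariance under $\Ad e^{itH}$ shows that $\tr(g(H)s_\mu s_{\mu'}^*g(H))=0$ unless $c=c'$. If $c=c'$, this number equals $\tr(s_{\mu'}^*s_\mu g(H+c)^2)$, and $s_{\mu'}^*s_\mu\in A$. So $\tr$ is determined by its restriction to $A\otimes C_0(\R)$, that is, by the Radon measures $m_v(g)=\tr(p_vg(H))$. These satisfy
\begin{equation}\label{CD}
m_v(g)=\sum_{s(e)=v}m_{r(e)}(g(\cdot+\lambda_e)).
\end{equation}
The positive solutions of \eqref{CD} form a closed translation invariant cone of Radon measures, which by Choquet's theorem is the closed convex hull of its extreme rays. If $c$ is the weight of a closed path through all vertices, then $m_v(g)\ge m_v(g(\cdot+c))$ for all $v$ and all $g\ge0$. An extreme solution is therefore proportional to its translate by $c$. Such $c$ generate a dense subgroup, so $dm_v=a_ve^{bs}ds$. By the Perron-Frobenius theorem $b=\beta$, and $(a_v)$ is unique up to a scalar.

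Thus Theorem~\ref{pimsner} applies to $\gamma$. It also applies to $\gamma\otimes{\rm id}_\JS$, which is the quasi-free dynamics of the bimodule $X\otimes\JS$ over $A\otimes\JS$.
\end{example}

Theorem~\ref{main} and Corollary~\ref{dual} now give the following.

\begin{corollary}\label{kishimoto}
Two aperiodic flows as in Example~\ref{graphs} are cocycle conjugate if and only if the algebras are isomorphic and the inverse temperatures are equal. Each such flow $\gamma$ is cocycle conjugate to $\gamma\otimes{\rm id}_\JS$, and its dual flow has the Rokhlin property.

In particular, let $2\le n<\infty$, and let $(\lambda_k)$ and $(\lambda_k')$ be $n$-tuples of positive numbers, each generating a dense subgroup of $\R$. The corresponding quasi-free flows on $\OO_n$ are cocycle conjugate if and only if the equations $\sum_ke^{-\beta\lambda_k}=1$ and $\sum_ke^{-\beta\lambda'_k}=1$ have the same solution.
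\end{corollary}

After a rescaling of time all these flows on $\OO_n$ are cocycle conjugate, so their crossed products are isomorphic. For $n=2$ the crossed product was known to be the stabilized Razak-Jacelon algebra for generic frequencies \cite{De,Rob}, and this now holds for every positive irrational ratio. The flows on $\OO_2$ with a negative irrational ratio have no KMS states and are mutually cocycle conjugate by \cite{Ki}. Hence all non-periodic quasi-free flows on $\OO_2$ are classified by their sets of inverse temperatures.

\begin{corollary}\label{all}
Let $Q$ be a unital Kirchberg algebra satisfying the UCT, and let $\beta\ne0$. Up to cocycle conjugacy, there is exactly one flow on $Q$ that forms a system of type $\III$ with comparison at inverse temperature $\beta$.
\end{corollary}

\begin{proof}
Uniqueness is Theorem~\ref{main}. For existence we may reverse time and assume that $\beta>0$. Let $G_i=\bigoplus_\NN K_i(Q)$, with the unilateral shift $S$. By \cite{El} there is a unital separable simple nuclear $\JS$-stable UCT algebra $A$, with a unique tracial state $\tau$, such that
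$$
K_0(A)=\Z[1/2]\oplus G_0,\qquad K_1(A)=G_1,\qquad[1_A]=(1,([1_Q],0,0,\dots)),
$$
and such that $\tau$ induces the first coordinate on $K_0(A)$. By the existence theorem for morphisms \cite{CGSTW}, there is a $*$-homomorphism $\rho\colon A\to M_k(A)$ that induces $1\oplus(S-1)$ on $K_0$ and $S-1$ on $K_1$.

Let $X=A\oplus\rho(1)A^k$, with left action ${\rm id}\oplus\rho$. It acts as $2\oplus S$ on $K_0(A)$ and as $S$ on $K_1(A)$. Pimsner's exact sequence \cite{Pim} shows that $\OX$ has the same $K$-theory and unit class as $Q$, and $\OX$ satisfies the UCT. Since $A$ is simple and $\Tr_\tau(1_{X^{\otimes n}})=2^n$, the algebra $\OX$ is simple \cite{Schw} and has no tracial state.

Put $D=\lambda_1\oplus\lambda_2$, where $e^{-\beta\lambda_1}+e^{-\beta\lambda_2}=1$ and $\lambda_1/\lambda_2$ is irrational. Then $\tau$ gives a $(\gamma,\beta)$-KMS state. As in Example~\ref{graphs}, a trace on the crossed product is determined by its restriction to $A\otimes C_0(\R)$. This restriction is $\tau\otimes m$, where $m$ solves \eqref{CD} for the graph with one vertex and two loops. So Theorem~\ref{pimsner} applies to $X$, and likewise to $X\otimes\JS$. By Theorem~\ref{main}, $\OX\cong\OX\otimes\JS$. Hence $\OX$ is purely infinite, and $\OX\cong Q$ by the Kirchberg-Phillips theorem, see \cite{Ph,Ro}.
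\end{proof}

\begin{remark}
The restriction on the type is needed in Corollary~\ref{kishimoto}. A rescaled gauge action on $\OO_n$ can have any nonzero inverse temperature, but it is periodic, and so it is not cocycle conjugate to a flow with a KMS state of type $\III$.

We do not know whether comparison holds for every equivariantly $\JS$-stable system of type $\III$ whose crossed product is simple and has a unique trace. Accordingly, Corollary~\ref{dual} gives only a partial answer to the question in \cite{Sz1} of whether all trace-scaling flows have the Rokhlin property.
\end{remark}

\begin{thebibliography}{CGSTW}

\bibitem[AH]{AH} H. Ando and U. Haagerup, \emph{Ultraproducts of von Neumann algebras}, J. Funct. Anal. \textbf{266} (2014).

\bibitem[CGSTW]{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $*$-homomorphisms I: Unital simple nuclear C$^*$-algebras}, arXiv:2307.06480.

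\bibitem[Co]{Co} A. Connes, \emph{Factors of type III$_1$, property $L'_\lambda$ and closure of inner automorphisms}, J. Operator Theory \textbf{14} (1985).

\bibitem[CS]{CS} A. Connes and E. St{\o}rmer, \emph{Homogeneity of the state space of factors of type III$_1$}, J. Funct. Anal. \textbf{28} (1978).

\bibitem[De]{De} A. Dean, \emph{A continuous field of projectionless C$^*$-algebras}, Canad. J. Math. \textbf{53} (2001).

\bibitem[El]{El} G. A. Elliott, \emph{An invariant for simple C$^*$-algebras}, Canadian Mathematical Society 1945--1995, Vol. 3, 1996.

\bibitem[ERS]{ERS} G. A. Elliott, L. Robert and L. Santiago, \emph{The cone of lower semicontinuous traces on a C$^*$-algebra}, Amer. J. Math. \textbf{133} (2011).

\bibitem[Ev]{Ev} D. E. Evans, \emph{On $\OO_n$}, Publ. Res. Inst. Math. Sci. \textbf{16} (1980).

\bibitem[Ga]{Ga} J. Gabe, \emph{A new proof of Kirchberg's $\OO_2$-stable classification}, J. Reine Angew. Math. \textbf{761} (2020).

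\bibitem[GS1]{GS1} J. Gabe and G. Szab\'o, \emph{The stable uniqueness theorem for equivariant Kasparov theory}, Amer. J. Math. (2025), arXiv:2202.09809.

\bibitem[GS2]{GS2} J. Gabe and G. Szab\'o, \emph{The dynamical Kirchberg-Phillips theorem}, Acta Math. \textbf{232} (2024).

\bibitem[Ha]{Ha} U. Haagerup, \emph{Connes' bicentralizer problem and uniqueness of the injective factor of type III$_1$}, Acta Math. \textbf{158} (1987).

\bibitem[HI]{HI} C. Houdayer and Y. Isono, \emph{Free independence in ultraproduct von Neumann algebras and applications}, J. London Math. Soc. \textbf{92} (2015).

\bibitem[Kas]{Kas} G. G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. \textbf{91} (1988).

\bibitem[Kir]{Kir} E. Kirchberg, \emph{Central sequences in C$^*$-algebras and strongly purely infinite algebras}, Operator Algebras: The Abel Symposium 2004, Springer, 2006.

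\bibitem[Ki]{Ki} A. Kishimoto, \emph{Rohlin flows on the Cuntz algebra $\OO_2$}, Internat. J. Math. \textbf{13} (2002).

\bibitem[KK]{KK} A. Kishimoto and A. Kumjian, \emph{Simple stably projectionless C$^*$-algebras arising as crossed products}, Canad. J. Math. \textbf{48} (1996).

\bibitem[LN]{LN} M. Laca and S. Neshveyev, \emph{KMS states of quasi-free dynamics on Pimsner algebras}, J. Funct. Anal. \textbf{211} (2004).

\bibitem[MS]{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\JS$-absorption of nuclear C$^*$-algebras}, Acta Math. \textbf{209} (2012).

\bibitem[Ne]{Ne} R. Neagu, \emph{Generic classification of the quasi-free flows on the Cuntz algebra $\OO_2$}, arXiv:2509.00829.

\bibitem[OP]{OP} D. Olesen and G. K. Pedersen, \emph{Some C$^*$-dynamical systems with a single KMS state}, Math. Scand. \textbf{42} (1978).

\bibitem[Ph]{Ph} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple C$^*$-algebras}, Doc. Math. \textbf{5} (2000).

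\bibitem[Pim]{Pim} M. V. Pimsner, \emph{A class of C$^*$-algebras generalizing both Cuntz-Krieger algebras and crossed products by $\Z$}, Fields Inst. Commun. \textbf{12} (1997).

\bibitem[Rob]{Rob} L. Robert, \emph{Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. \textbf{231} (2012).

\bibitem[R{\o}]{Ro} M. R{\o}rdam, \emph{Classification of nuclear, simple C$^*$-algebras}, Encyclopaedia Math. Sci. \textbf{126}, Springer, 2002.

\bibitem[Sch]{Sch} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. \textbf{192} (2020).

\bibitem[STW]{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear C$^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem[Schw]{Schw} J. Schweizer, \emph{Dilations of C$^*$-correspondences and the simplicity of Cuntz-Pimsner algebras}, J. Funct. Anal. \textbf{180} (2001).

\bibitem[Sz1]{Sz1} G. Szab\'o, \emph{The classification of Rokhlin flows on C$^*$-algebras}, Comm. Math. Phys. \textbf{382} (2021).

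\bibitem[Sz2]{Sz2} G. Szab\'o, \emph{On a categorical framework for classifying C$^*$-dynamics up to cocycle conjugacy}, J. Funct. Anal. \textbf{280} (2021).

\bibitem[Th1]{Th1} K. Thomsen, \emph{The universal property of equivariant $KK$-theory}, J. Reine Angew. Math. \textbf{504} (1998).

\bibitem[Th2]{Th2} K. Thomsen, \emph{An introduction to KMS weights}, arXiv:2204.01125.

\bibitem[To]{To} A. S. Toms, \emph{Flat dimension growth for C$^*$-algebras}, J. Funct. Anal. \textbf{238} (2006).

\end{thebibliography}

\end{document}
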